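\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diam}{\operatorname{diam}}

\title{Uniformization of Stein surfaces and positive scalar curvature}
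\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a contractible Stein surface admits a complete K\"ahler metric of uniformly positive scalar curvature if and only if it is biholomorphic to $\C^2$. No assumption is made on the rest of the curvature tensor, on the volume growth, or on the topology at infinity. In particular, no such metric exists on the product of the disc and the line, or on any exotic Stein $\R^4$. Thus a scalar curvature bound determines the complex structure of a contractible Stein manifold in complex dimension two, while it does not in any higher dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a complete K\"ahler manifold and let $S(\omega)=\operatorname{tr}_\omega\operatorname{Ric}(\omega)$ be its scalar curvature. We are interested in what the condition
\begin{equation}\label{eq:upsc}
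 S(\omega)\ge\kappa\qquad\text{for a constant }\kappa>0
\end{equation}
says about the complex structure. If $X$ is compact, integrating \eqref{eq:upsc} shows that $K_X$ is not pseudoeffective, and so $X$ is uniruled by Heier--Wong \cite{HW} and Ou \cite{Ou}. For compact K\"ahler surfaces the converse holds, by Yau \cite{Yau} and Brown \cite{Brown}. Sha and Wang \cite{SW} recently showed that it fails in every higher dimension. The link between scalar curvature and complex structure is therefore closest for surfaces.

On noncompact manifolds, the known uniformization theorems assume much more than \eqref{eq:upsc} about the curvature. Datar, Pingali and Seshadri \cite{DPS} proved that a complete noncompact K\"ahler surface of positive sectional curvature is biholomorphic to $\C^2$. A proof of Yau's conjecture, which draws the analogous conclusion from positive bisectional curvature in all dimensions, is given in the preprint \cite{OAI}. The results based on scalar curvature are topological. Chang, Weinberger and Yu \cite{CWY} showed that $\R^3$ is the only contractible $3$-manifold with a complete metric of uniformly positive scalar curvature. Chodosh, M\'aximo and Mukherjee \cite{CMM} found obstructions on certain contractible $4$-manifolds, including some exotic $\R^4$'s. These two lines of work suggest the following question.

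\begin{question}\label{q}
Which contractible Stein surfaces admit a complete K\"ahler metric of uniformly positive scalar curvature?
\end{question}

Our main result answers Question \ref{q} completely.

\begin{theorem}\label{thm:A}
Let $X$ be a connected Stein surface with $H_1(X,\Z)=H_2(X,\Z)=0$, for instance a contractible one. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $X$ admits a complete K\"ahler metric $\omega$ with $\inf_XS(\omega)>0$;
\item $X$ is biholomorphic to $\C^2$.
\end{enumerate}
\end{theorem}

The theorem excludes Ramanujam's surface \cite{Ram} and all exotic Stein $\R^4$'s, of which there are uncountably many \cite{Gompf}. It also excludes $\D\times\C$, where $\D$ is the unit disc. No Riemannian obstruction can detect this case, since $\D\times\C$ is diffeomorphic to $\C^2$. Passing to the universal cover, we see that an aspherical Stein surface satisfying (i) is covered by $\C^2$.

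The statement is special to dimension two. No open Riemann surface satisfies (i), by the Bonnet--Myers theorem, whereas $\C^2\times\D^{n-2}$ does for every $n\ge3$ (Appendix \ref{app}). We do not know whether the Stein hypothesis can be dropped.

The proof replaces integration over a compact manifold by an asymptotic mean. This mean singles out a field of meromorphic functions of finite height. A slope inequality over this field shows that $X$ is either an algebraic surface of logarithmic Kodaira dimension $-\infty$, or a product of a Riemann surface with $\C$. A separate argument, localized near infinity in the fibres, then rules out $\D\times\C$.

Several ideas are borrowed. The mean is a variant of the Nevanlinna theory based on diffusions, due to Atsuji \cite{Atsuji} and Dong \cite{Dong}. The slope inequality follows Bost \cite{Bost} and Bogomolov--McQuillan \cite{BM}, combined with the associated curves of Weyl and Ahlfors. The use of plurisubharmonic leafwise metrics to recognize fibrations by $\C$ goes back to Nishino \cite{Nishino} and Yamaguchi; see \cite{Brunella}.

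\section{The asymptotic mean and the field of finite height}

In this section, we attach a field of meromorphic functions to the metric and prove the dimension estimate in Proposition \ref{prop:dim}. Until the end of Section \ref{sec:disc}, $X$ is as in Theorem \ref{thm:A}, and $\omega$ is a complete K\"ahler metric satisfying \eqref{eq:upsc}.

\subsection{Conventions and $L^2$ tools}
Since $X$ is Stein and $H^2(X,\Z)=0$, every holomorphic line bundle on $X$ is trivial, and $\omega=\ddbar\varphi$ for a smooth function $\varphi$. Fix a nowhere vanishing holomorphic $2$-form $\Omega$. With $\Delta=\operatorname{tr}_\omega\ddbar$ and $|\nabla f|=|\partial f|$, we have
\[
 \Delta\varphi=2,\qquad \Delta\log|\Omega|^2=S(\omega)\ge\kappa .
\]
Lebesgue measure is denoted by $dA$. Integrals over $X$ refer to the volume form, scaled so that $|dz\wedge dw|^2dV=dA$ in local coordinates. Fix $o\in X$. By completeness, there are $\eta_j\in C_c^\infty(X,[0,1])$ with $\eta_j=1$ on $B(o,j)$ and $|\nabla\eta_j|\le1/j$. We abbreviate plurisubharmonic to psh, and set
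\[
 \cB_c=\Bigl\{F\in\mathcal O(X):\int|F|^2e^{-c\varphi}|\Omega|^2<\infty\Bigr\}.
\]
We use the following standard results.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item (H\"ormander \cite{Hor}.) Given a compact set, for all large $c$ the elements of $\cB_c$ realize arbitrary $1$-jets at any two of its points.
\item (Ohsawa--Takegoshi \cite{OT,Ohs}.) If $\psi$ is psh on $\D\times\C$, then holomorphic functions in $L^2(e^{-\psi}dA)$ on a fibre $\{z\}\times\C$ extend to such functions on $\D\times\C$. If $M$ is Stein, $\pi\colon M\to\C^n$ is locally biholomorphic, $\psi$ is psh on $M$ and $x\in M$, then some $g\in\mathcal O(M)$ satisfies $g(x)=1$ and
\[
 \int_M|g|^2e^{-\psi}(1+|\pi-\pi(x)|^2)^{-n-1}\pi^*dA\le C_ne^{-\psi(x)} .
\]
\item (Hartogs.) Let $R$ be the radius of convergence of a holomorphic family of germs $(\C,0)\to M$, with $M$ Stein. If $R$ is lower semicontinuous, then $-\log R$ is psh or identically $-\infty$. This applies to the integral curves of a holomorphic vector field.
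\end{enumerate}

\subsection{Construction of the mean}

\begin{lemma}\label{lem:weights}
There are positive numbers $\lambda_k\to0$ and nonnegative functions $p_0,p_k,\chi_k\in C_c^\infty(X)$, $k\ge1$, such that the $\chi_k$ are uniformly bounded, $\chi_k\le p_k$, $\int p_0=\int p_k=1$, and
\[
 \Delta\chi_k=\lambda_k(p_k-p_0),\qquad \int\chi_k\to1,\qquad \int p_k\log\frac{p_k}{\chi_k}\le1 .
\]
\end{lemma}

\begin{proof}
Fix a smooth probability density $p_0$ supported in $B(o,1)$, and fix $\lambda>0$. Put $\eta=\eta_j$. Let $\chi$ be the increasing limit of the Dirichlet solutions of
\[
 (\lambda\eta^{-3}-\Delta)\chi=\lambda p_0
\]
on an exhaustion of $\{\eta>0\}$. Then $0\le\chi\le\sup p_0$, and $\chi>0$ on $B(o,1)$. For each $a\ge2$, the function $\eta^a$ is a supersolution where $\eta$ is small, so $\chi=O(\eta^a)$. Interior estimates on balls of radius comparable to $\eta^2$ give the same decay for all derivatives. Hence $\chi$ and $p=\eta^{-3}\chi$ extend smoothly by zero. They satisfy $\Delta\chi=\lambda(p-p_0)$, and so $\int p=1$.

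Put $I=\int|\nabla\chi|^2/\chi$ and $A=\int p\log(p/\chi)$. Integration by parts gives
\[
 \lambda\int(p-p_0)\log\chi=-I,\qquad
 \lambda A=\int\log(\eta^{-3})\,\Delta\chi\le\frac3j\,I^{1/2}\Bigl(\int\eta^{-2}\chi\Bigr)^{1/2}\le\frac3j\,I^{1/2}.
\]
By (L1) there is $u=|F|^2e^{-c\varphi}|\Omega|^2$ with $\int u=1$, and $\Delta\log u\ge-2c$. Jensen's inequality gives $\int p\log u\le\int p\log p$. Therefore
\[
 -2c\le\lambda\int(p-p_0)\log u\le\lambda A-I+\lambda\int p_0\log(\chi/u).
\]
The last integral is bounded above independently of $j$. So $I$ stays bounded and $A\to0$ as $j\to\infty$. For $d=d(o,\cdot)$ we have $\lambda\int d\,(p-p_0)\le I^{1/2}$, whence $\int\chi\ge\int_{B(o,j)}p\to1$. Now take $\lambda_k=1/k$, and $j$ large in terms of $k$.
\end{proof}

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits and bounds in $k$ are understood along it.

\begin{definition}
The \emph{mean} of a function $\psi$ is $\av\psi=\lim_k\av\psi_k\in[-\infty,\infty]$, where $\av\psi_k=\lambda_k\int\psi p_k$. A function $G\ge0$ is \emph{tame} if $\av{\log(1+G)}=0$.
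\end{definition}

Sums, products and positive powers of tame functions are tame. For $\psi\in L^1_{\rm loc}$ we have
\begin{equation}\label{eq:green}
 \int\chi_k\Delta\psi=\av\psi_k+o(1).
\end{equation}
Thus psh functions have nonnegative mean, $\av\varphi=2$, and
\begin{equation}\label{eq:basic}
 \av{\log|F|^2}\ge0\quad\text{for }0\ne F\in\mathcal O(X),\qquad\av{\log|\Omega|^2}\ge\kappa .
\end{equation}
Jensen's inequality for the measure $p_k\,dV$, applied to $(1+G)\chi_k/p_k$, gives
\begin{equation}\label{eq:jensen}
 \int\log(1+G)\,p_k\le1+\log\Bigl(1+\int G\chi_k\Bigr).
\end{equation}
So $G$ is tame whenever $\int G\chi_k$ is bounded, and in particular when $G$ is integrable. Applied to the function $u$ above, this shows that $\av{\log|\Omega|^2}$ is finite.

\subsection{Heights and derivatives}
The \emph{height} of a nonzero tuple $f=(f_0,\dots,f_N)$ of holomorphic functions is $h(f)=\av{\log|f|^2}\ge0$. It is additive under tensor products. By \eqref{eq:basic}, it does not increase when a common factor is removed. Hence the quotients $f_1/f_0$ with $h(f_0,f_1)<\infty$ form a field $\cK$. Any finitely many elements of $\cK$ can be written as $f_i/f_0$ with $h(f)<\infty$.

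Tuples in $\cB_c$ have height at most $2c$. By (L1), the field $\cK$ contains local coordinates at every point, and
\begin{equation}\label{eq:sep}
 \text{if a biholomorphic germ $(X,x)\to(X,x')$ preserves each element of $\cK$, then $x=x'$.}
\end{equation}
If $h(f)<\infty$, then \eqref{eq:green} shows that
\begin{equation}\label{eq:fs}
 |f\wedge df|^2/|f|^4=\Delta\log|f|^2\quad\text{(on $\{f\neq0\}$) is tame.}
\end{equation}

We say that a nonzero holomorphic vector field $\xi$ has \emph{finite height} if $\av{\log|\xi|^2}<\infty$. By \eqref{eq:fs}, the holomorphic function $f_0^2\,\xi(f_i/f_0)$ is bounded by a tame multiple of $|\xi||f|^2$. Therefore $\av{\log|\xi|^2}>-\infty$. Moreover, if $\xi$ has finite height, then $\xi/\xi w$ is a derivation of $\cK$ for every $w\in\cK$ with $\xi w\ne0$.

For nonconstant $z=f_i/f_0$, the field $\xi$ defined by $\iota_\xi\Omega=f_0^2dz$ has finite height, by \eqref{eq:basic} and \eqref{eq:fs}. So if $z,w\in\cK$ and $dz\wedge dw\ne0$, then $\partial_z$ and $\partial_w$ preserve $\cK$.

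\begin{lemma}\label{lem:ld}
Let $0\ne\tau\in\mathcal O(X)$ have finite height. Let $\psi\ge2$ be psh on $\{\tau\ne0\}$, with $\psi+\log|\tau|^2$ locally bounded above on $X$. Then
\[
 \av{\log(1+|\nabla\psi|^2)}_k\le3\lambda_k\log(1+\av\psi_k)+o(1).
\]
In particular, $|dg/g|$ is tame for every nonzero $g\in\cK$.
\end{lemma}

\begin{proof}
The function $\psi-\log\psi+\log|\tau|^2$ extends to a psh function on $X$, whose Laplacian is at least $G=|\nabla\psi|^2/\psi^2$. By \eqref{eq:green}, $\int G\chi_k\le\av\psi_k+C$. Now use $1+|\nabla\psi|^2\le\psi^2(1+G)$, the bound \eqref{eq:jensen}, and $\int p_k\log\psi\le\log(\av\psi_k/\lambda_k)$. For the last assertion, take $\psi=\log(e^2+|g|^{\pm2})$.
\end{proof}

The next lemma controls the distance to infinity along the orbits of a vector field.

\begin{lemma}\label{lem:radius}
Let $\xi$ and $f$ have finite height, let $w=f_1/f_0$, and assume $\sigma:=f_0^2\,\xi w\neq0$. Put $\tau=\sigma f_0$ and $X^\circ=\{\tau\ne0\}$. Let $R(x)\in(0,\infty]$ be the radius of the largest disc on which the integral curve of $\xi/\xi w$ through $x$ exists in $X^\circ$. Then $\psi=\log(e^2+R^{-2})$ is psh on $X^\circ$, the function $\psi+\log|\tau|^4$ is locally bounded above on $X$, and
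\[
 \av\psi<\infty,\qquad \frac{|\xi w|}{|\xi|\,R}\,\mathbf 1_{\{R\le1\}}\ \text{ is tame}.
\]
\end{lemma}

\begin{proof}
The first claim follows from (L3), since $X^\circ$ is Stein. Locally on $X$, the field $\xi/\xi w$ is $O(1/|\tau|)$, and $|\tau|\ge|\tau(x)|/2$ on a ball of radius $c|\tau(x)|$ about $x$. So $R\ge c'|\tau|^2$ locally, and Lemma \ref{lem:ld} applies with $\tau^2$ in place of $\tau$.

Along an orbit on which it is finite, $R$ is a locally $1$-Lipschitz function of $w$. It decreases at unit rate towards a singular point on the circle of convergence. Hence $|\partial_wR|=1/2$ almost everywhere, and
\begin{equation}\label{eq:grad}
 \frac{|\xi w|}{|\xi|\,R}\le9|\nabla\psi|\qquad\text{a.e.\ on }\{R\le1\}.
\end{equation}
The function $T=|\sigma|/(|\xi||f|^2)\le|\xi w|/|\xi|$ is tame, and $\av{\log T}>-\infty$. So $\av{\log^+(1/T)}<\infty$. By \eqref{eq:grad},
\[
 \psi\le C+\log(1+|\nabla\psi|^2)+2\log^+(1/T).
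\]
Lemma \ref{lem:ld} now gives $\av\psi_k\le C+3\lambda_k\log(1+\av\psi_k)$. Thus $\av\psi<\infty$. The same lemma then shows that $|\nabla\psi|$ is tame, and \eqref{eq:grad} finishes the proof.
\end{proof}

\subsection{The dimension estimate}
We distinguish two cases, and define numbers $r,\mu$ and a subfield $\cC\subset\cK$ in each.
\begin{itemize}
\item \emph{The algebraic case:} $\av{\log|\xi|^2}\ge0$ for every nonzero holomorphic vector field $\xi$. Put $r=2$, $\mu=\kappa/2$ and $\cC=\C$. Fix $z,w\in\cK$ with $dz\wedge dw\ne0$.
\item \emph{The foliated case:} $\mu:=-\av{\log|\xi|^2}>0$ for some $\xi$. Dividing by a holomorphic function, we may assume that $\xi$ has isolated zeros. Put $r=1$ and $\cC=\{g\in\cK:\xi g=0\}$. Fix $w\in\cK\setminus\cC$.
\end{itemize}
Let $\mathcal F=T_X$ in the first case. In the second, let $\mathcal F\subset T_X$ be the line bundle spanned by $\xi$ away from its zeros, with the induced metric.

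\begin{lemma}\label{lem:slope}
If $s$ is a nonzero holomorphic section of $\Lambda^m\operatorname{Sym}^j\mathcal F^*$ outside a discrete set, then $\av{\log|s|^2}\ge\mu jm$.
\end{lemma}

\begin{proof}
Holomorphic functions extend across discrete sets. In the foliated case $m\le1$, and it suffices to apply \eqref{eq:basic} to the value of $s$ on $\xi^{\otimes jm}$.

In the algebraic case, the bundle is an orthogonal sum of bundles $\operatorname{Sym}^dT_X^*\otimes K_X^{(jm-d)/2}$. By \eqref{eq:basic}, it is enough to prove $\av{\log|s|^2}\ge d\kappa/2$ for a nonzero section $s$ of $\operatorname{Sym}^dT^*_X$ with $d>0$. We regard $s$ as a binary form at each point.

Suppose that some $\mathrm{SL}_2$-invariant $J$ of degree $l>0$ does not vanish identically on $s$. Then $J(s)$ is a nonzero section of $K_X^{dl/2}$ with $|J(s)|\le C|s|^l$, and \eqref{eq:basic} gives the claim. Otherwise, by Hilbert's criterion, $s$ has at the general point a root of multiplicity $l>d/2$. This root is unique, so it is spanned by a holomorphic vector field $\xi$ with isolated zeros. Then $s=(\iota_\xi\Omega)^lq$, where $q$ is holomorphic and $F=q(\xi,\dots,\xi)\ne0$. Hence $|s|\ge c|\Omega|^l|\xi|^{2l-d}|F|$, and $\av{\log|s|^2}\ge l\kappa$.
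\end{proof}

\begin{proposition}\label{prop:dim}
There is a constant $C$ such that every tuple $f$ of finite height with $f_0\ne0$ satisfies
\[
 \dim_{\cC}\sum_i\cC\cdot f_i/f_0\le C(1+h(f))^r .
\]
Consequently, $\cK$ is a finite extension of $\C(z,w)$ in the algebraic case, and of $\cC(w)$ in the foliated case.
\end{proposition}

\begin{proof}
Let $\partial^\alpha$ denote the monomials in $\partial_z,\partial_w$, respectively in $\xi/\xi w$. Define
\[
 V^j=\Bigl\{v\in\cK^{N+1}:\sum_iv_i\,\partial^\alpha(f_i/f_0)=0\text{ for }|\alpha|<j\Bigr\},\qquad m_j=\dim V^j/V^{j+1},\qquad m=\sum_jm_j .
\]
The space $\bigcap_jV^j$ has codimension $m$ and is stable under differentiation. So its reduced echelon basis has entries in $\cC$, and the dimension to be estimated is at most $m$.

Each $V^j$ has a holomorphic Pl\"ucker vector $P_j$ of finite height with isolated zeros, and we take $P_0=1$. Outside a discrete set, $V^j$ is thus a subbundle of $X\times\C^{N+1}$. For $v$ in its fibre at $x$, the function $\sum v_if_i$ vanishes to order at least $j$ at $x$ along $\mathcal F$. Taking the $j$th derivative defines a holomorphic, generically injective map
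\[
 D_j\colon V^j/V^{j+1}\longrightarrow\operatorname{Sym}^j\mathcal F^* .
\]
If $v$ is a local section of $V^j$ and $\zeta\in\mathcal F$, then $\zeta v\in V^{j-1}$ and $D_j(v)(\zeta,\cdot)=-D_{j-1}(\zeta v)$. The class of $\zeta v$ modulo $V^j$ is the second fundamental form of $V^j$. Its squared norm is $\Delta\log|P_j|^2$, which is tame by \eqref{eq:fs}. By induction, $|D_j|/|f|$ is tame.

Apply Lemma \ref{lem:slope} to the image under $\det D_j$ of the frame $P_j\otimes P_{j+1}^{-1}$. This gives
\[
 \mu jm_j\le m_jh(f)+h(P_j)-h(P_{j+1}).
\]
Summing over $j$, we get $\mu\sum jm_j\le m\,h(f)$. So the indices $j\le2h(f)/\mu$ account for at least half of $m$. Since $m_j\le(j+1)^{r-1}$, the estimate follows.

Finally, let $g_1,\dots,g_d\in\cK$ be linearly independent over $\C(z,w)$, respectively $\cC(w)$. Multiply them by all monomials of degree at most $l$ in $z,w$, respectively $w$. The estimate gives $d\binom{l+r}{r}\le C(C_g+C'l)^r$, where $C'$ does not depend on the $g_i$. Letting $l\to\infty$ bounds $d$.
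\end{proof}

\section{The complex structure in the two cases}

In this section, we show that $X$ is $\C^2$ in the algebraic case, and is $\C^2$ or $\D\times\C$ in the foliated case.

\subsection{The algebraic case}

\begin{proposition}\label{prop:alg}
In the algebraic case, $X$ is biholomorphic to $\C^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the complement of a curve in $X$ is affine.}
Write $w=f_1/f_0$ and $z=f_2/f_0$ with $h(f)<\infty$, and apply Lemma \ref{lem:radius} to the field given by $\iota_\xi\Omega=f_0^2dz$. Then $\xi/\xi w=\partial_w$ and $\sigma\Omega=\pm f_0^4\,dz\wedge dw$. So $\pi=(z,w)\colon X^\circ\to\C^2$ is locally biholomorphic. Let $W$ be the normalization of $\C^2$ in the finite extension $\cK$. Then $\pi$ lifts to a locally biholomorphic map $X^\circ\to W$, which is injective by \eqref{eq:sep}. We regard $X^\circ$ as an open subset of $W$.

Let $\cH$ be the space of $g\in\mathcal O(X^\circ)$ with
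\[
 \int|g|^2e^{-\psi}(1+|\pi|^2)^{-3}|dz\wedge dw|^2<\infty .
\]
For $g\in\cH$, the function $\tau^5g$ is locally $L^2$ on $X$, hence holomorphic. If $g_1,\dots,g_N\in\cH$, there is an integrable function $G$ such that
\[
 \log\Bigl(1+\sum|g_i|^2\Bigr)\le\log(1+G)+\psi+3\log(1+|\pi|^2)+\log^+|dz\wedge dw|^{-2}.
\]
The first term has mean zero, and the next two have finite mean. So does the last, because $|dz\wedge dw|\ge T:=|\sigma||\Omega|/|f|^4$, where $T$ is tame and $\av{\log T}>-\infty$. Thus the height of $(\tau^5,\tau^5g_1,\dots,\tau^5g_N)$ is bounded independently of $N$ and the $g_i$. By Proposition \ref{prop:dim}, $\cH$ is a finite-dimensional subspace of $\cK=\C(W)$.

By (L2), an orthonormal basis of $\cH$ satisfies $\sum|g_i|^2\ge c\,e^{\psi}(1+|\pi|^2)^{-3}$. Repeat the construction with $z$ and $w$ interchanged, which does not change $X^\circ$. Choose a polynomial $P\ne0$ such that $U=W\setminus\{P(z,w)=0\}$ is \'etale over $\C^2$ and both bases are regular on $U$. Near any $q\in U$, the radii of existence in $X^\circ$ of $\partial_z$ and $\partial_w$ are then bounded below. So $X^\circ$ contains a bidisc of fixed size about each of its points close to $q$. It follows that $X^\circ\cap U$ is closed in $U$. Hence $U\subset X^\circ$, and $X\setminus U$ is an analytic curve.

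\emph{Step 2: $X$ is quasi-projective.}
Each irreducible component of $X\setminus U$ has a global defining function. By taking residues, the logarithmic differentials of these functions are independent in the finite-dimensional space $H^1(U,\C)$. So there are finitely many components. Since $\cK$ contains local coordinates at every point, it has a smooth projective model $Y$, dominating a compactification of $U$, such that $X\dashrightarrow Y$ contracts no curve.

The normalized graph $\widetilde X$ maps to $Y$ with discrete fibres, and injectively on a dense open set. So it is an open subset of $Y$. The exceptional curves of $\widetilde X\to X$ lie outside a Zariski open subset of $Y$, and hence are finite in number. Thus $\widetilde X\to X$ is a finite sequence of point blowups. Performing the corresponding blowdowns on $Y$, we may assume that $X$ is open in $Y$, with complement contained in a curve. As $X$ is Stein, Hartogs' extension theorem shows that $D=Y\setminus X$ is a union of components of this curve. After blowing up points of $D$, it has simple normal crossings.

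\emph{Step 3: the logarithmic Kodaira dimension is $-\infty$.}
Suppose that $0\ne s\in H^0(Y,m(K_Y+D))$ with $m\ge1$. Near each point of $Y$, the bundle $K_Y+D$ is generated by $d\log g\wedge d\log g'$ for some $g,g'\in\cK$. By compactness and Lemma \ref{lem:ld}, $|s|$ is tame. But $s/\Omega^m$ is holomorphic on $X$, so \eqref{eq:basic} gives $\av{\log|s|^2}\ge m\kappa$, a contradiction.

By Fujita and Miyanishi--Sugie \cite{Fujita,MS}, a smooth algebraic surface with the integral homology of a point and logarithmic Kodaira dimension $-\infty$ is isomorphic to $\C^2$.
\end{proof}

\subsection{The leaves in the foliated case}
A \emph{leaf} means a leaf of $\mathcal F$ in $\{\xi\ne0\}$.

\begin{lemma}\label{lem:liouville}
Let $X'$ be the complement of a curve in $X$. Let $\rho\ge0$ be a function on $X'$ such that $\log\rho$ is psh or identically $-\infty$. Suppose that $|v|\rho(x)\le8/a$ for every injective holomorphic map $\gamma$ from $\{|\zeta|<a\}$ to a leaf with $\gamma(0)=x\in X'$ and $\gamma'(0)=v\xi(x)$. Then $\rho\equiv0$.
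\end{lemma}

\begin{proof}
Suppose not. Flow boxes of $\xi$ show that $\rho$ is bounded near every point where $\xi\ne0$. So $\log\rho$ extends to a psh function on $X$, and $\av{\log\rho^2}\ge0$. The integral curves of $\xi/\xi w$ are injective, so in the notation of Lemma \ref{lem:radius},
\[
 \frac{\rho}{|\xi|}\le\frac{8\,|\xi w|}{|\xi|\min(R,1)} .
\]
By that lemma and \eqref{eq:fs}, the right side is tame on $\{|w|\le1\}$. The same argument with $1/w$ covers $\{|w|\ge1\}$. Hence $\av{\log\rho^2}\le\av{\log|\xi|^2}<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:leaves}
There are a function $\beta\in\mathcal O(X)$ and the complement $X'$ of a curve such that each leaf meeting $X'$ is biholomorphic to $\C$, and its affine coordinate $y$ satisfies $\xi^2y=\beta\,\xi y$.
\end{lemma}

\begin{proof}
The field $\cC$ is algebraically closed in $\cK$. By Proposition \ref{prop:dim}, $\cK$ is the function field of a geometrically connected curve over $\cC$. So there are a smooth affine variety $B$ with $\C[B]\subset\cC$, and a smooth projective family $\cY\to B$ of connected curves, such that $\cK=\cC\cdot\C(\cY)$. On the complement $X'$ of a curve, the induced map $\Psi\colon X'\to\cY$ is holomorphic and $d\Psi(\xi)\neq0$.

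The leaf $\Lambda_x$ through $x\in X'$ is mapped holomorphically to one fibre $Z_x$. This map is injective. Indeed, if two points of $\Lambda_x\cap X'$ have the same image, then holonomy along the leaf and a fibre coordinate on $\cY$ identify their neighbourhoods. The identification preserves $\cC$ and $\C(\cY)$, so the points coincide by \eqref{eq:sep}. Injectivity outside a discrete subset of $\Lambda_x$ implies injectivity.

Let $\rho(x)$ be the supremum of $|\alpha(d\Psi(\xi(x)))|$ over the holomorphic $1$-forms $\alpha$ on $Z_x$ of unit $L^2$ norm. Its logarithm is psh or identically $-\infty$, by the positivity of the relative Bergman kernel \cite{BP}. The mean value inequality gives the bound required in Lemma \ref{lem:liouville}. So $\rho\equiv0$, which means that $Z_x\cong\PP^1$.

The compact set $E_x=Z_x\setminus\Psi(\Lambda_x)$ is nonempty, as $X$ is Stein. For $e\in E_x$, let $y_e$ be an affine coordinate on $Z_x\setminus\{e\}$. Put
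\[
 K(x)=\{(\xi^2y_e/\xi y_e)(x):e\in E_x\}\subset\C,\qquad H(x,v)=\max_{k\in K(x)}\operatorname{Re}(vk).
\]
We claim that $H$ is psh on $X'\times\C^*$. Trivialize $\cY$ locally over $B$, with a fibre coordinate $y$ which is finite at the points under consideration. Then $K(x)$ consists of the numbers
\[
 \xi^2y/\xi y+2k_e\,\xi y,\qquad k_e=1/(e-y(x)),\quad e\in E_x .
\]
So it suffices to treat $\max_e\operatorname{Re}(vk_e)$. The set $E_x$ is upper semicontinuous in $x$: by the argument principle, values close to one taken by $y$ on a leaf are taken on all nearby leaves.

For $v\ne0$ and $b\in\C$, let $\gamma$ be the germ in $\Lambda_x$ with $y(\gamma(\zeta))=y(x)+v\zeta/(1-b\zeta)$. Consider the germ $(\gamma,\gamma'/\xi)$ in the Stein manifold $X\times\C$. By uniqueness for differential equations, none of its continuations reaches a zero of $\xi$. Hence the reciprocal of its radius of convergence is exactly $\max_e|vk_e+b|$, which is psh by (L3). Subtracting $b$ and letting $b\to+\infty$, we obtain $\max_e\operatorname{Re}(vk_e)$ as a decreasing limit. This proves the claim.

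It follows that $|v|\diam K(x)=\sup_\theta\bigl(H(x,e^{i\theta}v)+H(x,-e^{i\theta}v)\bigr)$ is psh. So $\log\diam K$ is psh or identically $-\infty$. For $\gamma$ as in Lemma \ref{lem:liouville}, write $\gamma'=v(\zeta)\xi$. Bieberbach's inequality for the univalent function $y_e\circ\gamma$ reads
\begin{equation}\label{eq:bieb}
 |v(0)k+v'(0)/v(0)|\le4/a\qquad\text{for }k\in K(x).
\end{equation}
Lemma \ref{lem:liouville} gives $\diam K\equiv0$. Thus $E_x$ is a point and $K(x)=\{\beta(x)\}$. The function $\operatorname{Re}(v\beta(x))$ is psh and odd in $v$, hence pluriharmonic, and so $\beta$ is holomorphic on $X'$. By \eqref{eq:bieb} it is bounded near each point where $\xi\ne0$. Therefore it extends to $X$.
\end{proof}

\subsection{The product structure}

\begin{proposition}\label{prop:fol}
In the foliated case, $X$ is biholomorphic to $\C^2$ or to $\D\times\C$.
\end{proposition}

\begin{proof}
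The integral curves of $v\xi-v^2\beta\,\partial_v$ on $X\times\C$ are the geodesics of an affine structure on the leaves. By Lemma \ref{lem:leaves}, those starting in $X'\times\C$ are entire. By (L3), all of them are. So each leaf is complete, and is a quotient of $\C$ by translations. For a small transversal disc $T$, the geodesics with initial velocity $\xi$ define a local biholomorphism
\[
 \Phi\colon T\times\C\longrightarrow X .
\]
The map $\Phi(z,\cdot)$ is injective for general $z\in T$. Since $\cK$ has transcendence degree at least two, there is a nonconstant $g\in\cC$. It forces every holonomy germ to have finite order. So a nonzero period of $\Phi(0,\cdot)$ would have a multiple which persists on nearby leaves, and this is impossible. Hence \emph{every} leaf is biholomorphic to $\C$.

A zero of $\xi$ would lie on an irreducible component of a level curve of $g$. The normalization of this component would contain a leaf as a proper open subset, and so would be $\PP^1$. Thus $\xi$ has no zeros. Consequently $g\colon X\to\PP^1$ is holomorphic, and the leaves are the components of its fibres.

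We now show that the leaf space is a Riemann surface. Leaves with different values of $g$ are separated by $g$. Let $\Lambda_1,\Lambda_2$ be leaves, possibly equal, with the same value, which we take to be $0$. Choose transversals $T_i$ on which $g=z_i^{a_i}$, with $g(T_1)=g(T_2)$, and let $\Phi_i$ be the associated maps. Let $F$ be a global defining function of $\Lambda_1$. Then $F\circ\Phi_1=z_1e^{G}$ with $G\in\mathcal O(T_1\times\C)$.

Parametrize a branch of $\{z_1^{a_1}=z_2^{a_2}\}$ by $(t^m,\zeta t^{m'})$. Let $O$ be the set of $t\ne0$ for which these two points lie on one leaf, and suppose $O\neq\varnothing$. The set $O$ is open, and
\[
 \Phi_2(\zeta t^{m'},0)=\Phi_1(t^m,b(t))
\]
for a holomorphic function $b$ on $O$. Moreover $b\to\infty$ at each boundary point of $O$ in the punctured disc. By Rad\'o's theorem, the complement of $O$ in the punctured disc is discrete. So $O$ contains a circle about $0$. Along this circle, $F$ applied to the right side has winding number $m>0$. Hence $F$ vanishes somewhere on $T_2$, and $\Lambda_2=\Lambda_1$. This shows that the leaf space is Hausdorff.

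Now take $T_1=T_2$, so that $m=m'=1$ and $\zeta^a=1$ with $a=a_1$. For $t$ on the circle, $\Phi(\zeta t,y)=\Phi(t,A_ty)$ with affine maps $A_t$ depending continuously on $t$. The function $G(t,A_ty)-G(\zeta t,y)$ is a continuous logarithm of $\zeta$, hence a constant $c$. Summing over the preimages of one point of $X$ above $t,\zeta t,\dots,\zeta^{a-1}t$ gives $ac=0$. So $\zeta=1$, and $\Phi$ is injective.

Thus $X$ is a holomorphic $\C$-bundle over a Riemann surface $\Sigma$. Since $H_1(\Sigma,\Z)=H_2(\Sigma,\Z)=0$, the base is $\C$ or $\D$. Affine line bundles over these are trivial.
\end{proof}

\section{The product of the disc and the line}\label{sec:disc}

In this section, we rule out $\D\times\C$. The mean above is taken from a fixed base point, and we no longer use it. Instead, we construct a finite measure concentrated near $\D\times\{\infty\}$ which violates the following inequality.

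\begin{lemma}\label{lem:test}
Let $u\ge0$ be integrable on $X$, with $\log u\in L^1_{\rm loc}$ and $\Delta\log u\ge q$ for a bounded measurable function $q$. Then $\int qu\le0$. In particular, $\cB_c=0$ for $c<\kappa/2$.
\end{lemma}

\begin{proof}
The function $v=\sqrt u$ is locally bounded and satisfies $\Delta v\ge qv/2$, so it lies in $W^{1,2}_{\rm loc}$. Testing with $\eta_j^2v$ gives $\int\eta_j^2qu\le2\int|\nabla\eta_j|^2u\to0$. For the last claim, take $u=|F|^2e^{-c\varphi}|\Omega|^2$ and $q=\kappa-2c$.
\end{proof}

\subsection{An inequality for convex functions}
Let $f$ be smooth, convex and nonincreasing on $[s_0,\infty)$. For $0<\delta\le1$ and $x>0$, consider the probability densities
\[
 b_{\delta,x}(s)=e^{-\delta(f(s)+xs)}\Big/\int_{s_0}^\infty e^{-\delta(f(y)+xy)}dy .
\]
A single $b_{1,x}$ does not dominate $b_{\delta,x}$, but a mixture of them dominates an average of the $b_{\delta,x}$, with a constant independent of $f$.

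\begin{lemma}\label{lem:convex}
Let $x_1>0$. Suppose that $s-2/x_1\ge s_0$ and $f'\ge-x_1/2$ on $[s-2/x_1,\infty)$. Then for all $\nu>0$,
\[
 \frac1\nu\int_\nu^{2\nu}b_{\delta,x}(s)\,dx\le C_\delta\int_0^{x_1}\frac{\nu^{1/2}}{(x+\nu)^{3/2}}\,b_{1,x}(s)\,dx,
\]
where $C_\delta$ depends only on $\delta$.
\end{lemma}

\begin{proof}
Put $x_0=-f'(s)$ and $g(y)=f(s+y)-f(s)+x_0y\ge0$, with $g=+\infty$ for $y<s_0-s$. Then
\[
 1/b_{\delta,x}(s)=\int_\R e^{-\delta(g(y)+(x-x_0)y)}dy .
\]
Let $A$ be maximal such that $g\le1$ on $[-A,A]$. By hypothesis, $A\ge2/x_1$. Put $m=\max(4\nu,x_0,1/A)$.

By convexity, $g(y)\ge|y|/A$ either for all $y>A$ or for all $y<-A$. In the first case $x_0\ge1/A$, and we take $x_0-x\in[\frac1{4A},\frac1{2A}]$. In the second case we take $x-x_0$ in this interval. These values of $x$ lie in $(0,x_1)$ and satisfy $b_{1,x}(s)\ge1/(8A)$. So the integral on the right is at least $c\,\nu^{1/2}A^{-2}m^{-3/2}$, with $c>0$ absolute.

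Integrating only over $[-A,A]$, or only over $[0,\infty)$, gives
\[
 b_{\delta,x}(s)\le\frac{2e}Ae^{-\delta A|x-x_0|/2},\qquad b_{\delta,x}(s)\le x .
\]
If $m=4\nu$, the first bound shows that the left side is at most $C_\delta/(\nu A^2)$, as required. Otherwise, the geometric mean of the two bounds shows that it is at most $C\nu^{1/2}A^{-1/2}e^{-\delta Ad/4}$, where $d$ is the distance from $x_0$ to $[\nu,2\nu]$. This suffices when $m=1/A$. When $m=x_0$ we have $d\ge x_0/2$, and we use $e^{-\delta Ax_0/8}\le C_\delta(Ax_0)^{-3/2}$.
\end{proof}

\subsection{The fibres and their potentials}
Assume that $X=\D\times\C$, with coordinates $(z,w)$ and $\Omega=dz\wedge dw$. Put $t=\log|w|^2$. Let $\bar\varphi(z,t)$ be the average of $\varphi$ over the circle $|w|^2=e^t$. Let $\mu_z$ be the restriction of $\omega/2\pi$ to $\{z\}\times\C$, and let $a(z)$ be its total mass. Then $\bar\varphi$ is psh, and $\partial_t\bar\varphi=\mu_z\{|w|^2<e^t\}$ increases to $a(z)$.

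The function $a$ is bounded. Indeed, if $ca(z)>2$, then $c\varphi(z,\cdot)$ is the sum of a subharmonic function, $2\log(1+|w|^2)$, and a bounded function. The two parts of (L2) give $\cB_c\ne0$. So $a\le4/\kappa$ by Lemma \ref{lem:test}. Rescaling $\omega$ and $\kappa$, we assume $\sup a=1$.

For $\theta<1$, the function $\inf_{t>0}(\bar\varphi-\theta t)$ is subharmonic by Kiselman's minimum principle \cite{Kis}. It is finite where $a>\theta$ and equals $-\infty$ where $a<\theta$. Hence $a=1$ outside a polar set $E\subset\D$. For $z\notin E$, put
\[
 P_z(w)=\varphi(z,0)+\int\log|1-w/\zeta|^2\,d\mu_z(\zeta).
\]
Then $P_z-\bar\varphi=\int\log|1-q|^2d\mu_z$, where $q$ is whichever of $w/\zeta$ and $\zeta/w$ has modulus at most one. So $P_z\le\bar\varphi+\log4$. The part $|\zeta|^2\le e^{t-2}$ of this integral is bounded. Applying Jensen's inequality to the remaining part, we find an absolute constant $C_0$ such that
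\begin{equation}\label{eq:circle}
 \operatorname*{avg}_{|w|^2=e^t}e^{c(\bar\varphi-P_z)}\le C_0\qquad\text{if }0\le c\le2\ \text{ and }\ c\,\mu_z\{|\zeta|^2>e^{t-2}\}\le\tfrac15 .
\end{equation}

\begin{lemma}\label{lem:normal}
After subtracting a pluriharmonic function from $\varphi$, we have $\varphi\le\bar\varphi+\log4$ everywhere, and $\varphi(z,\cdot)=P_z$ for all $z\notin E$.
\end{lemma}

\begin{proof}
For $z\notin E$, write $\varphi(z,\cdot)=P_z+2\operatorname{Re}h_z$ with $h_z$ entire and $h_z(0)=0$. Let $c=3/2$. By the above bounds on $P_z$, the entire functions in $L^2(e^{-c\varphi(z,\cdot)}dA)$ are exactly the multiples of $e^{ch_z}$. By (L2) there is $0\ne F\in\cB_c$. For almost every $z$ we then have $F(z,\cdot)=F(z,0)e^{ch_z}$. So the zero set of $F$ is a union of fibres, and $F=F(z,0)e^{cH}$ with $H$ holomorphic and $H(z,0)=0$. Replace $\varphi$ by $\varphi-2\operatorname{Re}H$. The inequality now holds for almost every $z$, hence everywhere by continuity. It forces the harmonic function $\varphi(z,\cdot)-P_z$ to vanish for each $z\notin E$.
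\end{proof}

\subsection{The test measure}

\begin{proposition}\label{prop:disc}
There is no complete K\"ahler metric on $\D\times\C$ satisfying \eqref{eq:upsc}.
\end{proposition}

\begin{proof}
Suppose that there is one, normalized as above. Put $\delta=\min(\kappa/8,1/10)$, and fix $\varepsilon>0$ with $(4\pi(4+\kappa)+1)\varepsilon<\kappa/2$. Let $M$ be the constant in \eqref{eq:lateral} below, which depends only on $\delta$. Since $E$ is polar, we can choose $r\in(9/10,1)$ such that $\varepsilon(1-r^2)^{-1/2}\ge M$ and the circle $|z|=r$ avoids $E$. By Dini's theorem, $\partial_t\bar\varphi\to1$ uniformly on this circle. Fix $t_0$ such that $\partial_t\bar\varphi\ge9/10$ there for $t\ge t_0-2$.

\emph{Step 1: two densities.} For $0<x<1$, set
\[
 Z_x(z)=\int_\C e^{-(1+x)\varphi}dA(w),\qquad Y_{\delta,x}(z)=\int_{t_0}^\infty e^{\delta(t-(1+x)\bar\varphi)}dt .
\]
Both are finite for $z\notin E$. Since $\varphi(z,\cdot)\le\log(1+|w|^2)+O(1)$, an entire function in $L^2(e^{-(1+x)\varphi(z,\cdot)}dA)$ is constant. So $1/Z_x$ is the fibrewise Bergman kernel, and $-\log Z_x$ is subharmonic by Berndtsson's theorem \cite{Ber06}. The function $-\log Y_{\delta,x}$ is subharmonic by the complex Pr\'ekopa theorem for rotation invariant psh weights \cite{Ber98}. Since $\partial_t\bar\varphi\le1$, there is $c_1>0$ such that
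\begin{equation}\label{eq:large}
 Y_{\delta,x}(z)\ge c_1/x\quad\text{and}\quad Y_{1,x}(z)\ge c_1/x\qquad\text{for }|z|\le r,\ 0<x<1 .
\end{equation}
By \eqref{eq:circle}, $Z_x-\pi C_0Y_{1,x}$ is bounded above on $|z|=r$, uniformly in $x$. So we can fix $x_1\in(0,1)$ with
\begin{equation}\label{eq:ZY}
 Z_x\le4C_0Y_{1,x}\qquad\text{for }|z|=r,\ 0<x\le x_1 .
\end{equation}
For $0<\nu<1/2$, define
\begin{align*}
 U&=\frac1{\pi|w|^2\,\nu}\int_\nu^{2\nu}\frac{e^{\delta(t-(1+x)\varphi)}}{Y_{\delta,x}(z)}\,dx,\\
 V&=\frac{\varepsilon}{(1-|z|^2)^{1/2}}\int_0^{x_1}\frac{\nu^{1/2}}{(x+\nu)^{3/2}}\,\frac{e^{-(1+x)\varphi}}{Z_x(z)}\,dx .
\end{align*}
Integrals of functions with psh logarithm again have psh logarithm. So $\log V+2\varphi$ is psh, and $\log U+2\delta\varphi$ is psh on $\{w\ne0\}$. Thus
\begin{equation}\label{eq:curv}
 \Delta\log(U|\Omega|^2)\ge\kappa/2\quad(w\ne0),\qquad\Delta\log(V|\Omega|^2)\ge-4,\qquad\int V\,dA\le4\pi\varepsilon .
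\end{equation}

\emph{Step 2: comparison over $|z|=r$.} For such $z$ and $t\ge t_0$, use $s=\bar\varphi(z,t)$ as the variable, and put $f(s)=s-t$. Then $f$ is convex and nonincreasing, $1\le dt/ds\le10/9$, and
\[
 t-(1+x)\bar\varphi=-(f(s)+xs).
\]
Since $f'\to0$ uniformly in $z$, there is $t_1>t_0$, independent of $\nu$, such that Lemma \ref{lem:convex} applies whenever $t\ge t_1$. The difference $d=\bar\varphi-\varphi\ge-\log4$ satisfies $e^{\delta(1+x)d}\le16\,e^{(1+x')d}$ for all $x,x'\in(0,1)$. Combining this with Lemma \ref{lem:convex} and \eqref{eq:ZY}, we obtain a constant $M$, depending only on $\delta$, such that
\begin{equation}\label{eq:lateral}
 U\le M\,\frac{(1-r^2)^{1/2}}{\varepsilon}\,V\le V\qquad\text{on }\{|z|=r,\ t\ge t_1\}.
\end{equation}

\emph{Step 3: gluing.} By (L1), there are $c\ge2$ and $F_1,\dots,F_N\in\cB_c$ such that $V_0=\sum|F_i|^2e^{-c\varphi}$ is positive on the compact set $\{|z|\le r,\ t=t_1\}$. Scale the $F_i$ so that $(2c+\kappa)\int V_0\,dA\le\varepsilon$. Let $Q=\{|z|<r,\ t>t_1\}$.

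For $z\notin E$, the integral of $U$ over $\{t>t_0\}$ in the fibre lies between $1$ and $C_0$. The lower bound is Jensen's inequality, and the upper bound is \eqref{eq:circle}, since $2\delta\le1/5$. By \eqref{eq:large}, $U=O(\nu)$ on $\{|z|\le r,\ t_0\le t\le t_1\}$. So for small $\nu$,
\[
 1\le\int_QU\,dA<\infty,\qquad U\le\max(V,V_0)\quad\text{on }\partial Q .
\]
Define $u=\max(U,V,V_0)|\Omega|^2$ on $Q$, and $u=\max(V,V_0)|\Omega|^2$ elsewhere. Then $u$ is integrable, and $\log(u/|\Omega|^2)+c\varphi$ is psh on $X$ by the gluing lemma.

Put $q=\kappa/2$ on $Q\cap\{U>\max(V,V_0)\}$. At the other points, put $q=-4$ if $V>V_0$, and $q=-2c$ otherwise. Regularizing the maxima and using \eqref{eq:curv}, we get $\Delta\log u\ge q$ away from $\partial Q$. This also holds across $\partial Q$, which has measure zero, because $\Delta\log u+2c$ is a positive measure. But
\[
 \int qu\ge\frac\kappa2\int_QU\,dA-(4+\kappa)\int V\,dA-(2c+\kappa)\int V_0\,dA
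 \ge\frac\kappa2-(4\pi(4+\kappa)+1)\varepsilon>0,
\]
which contradicts Lemma \ref{lem:test}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (i). In the algebraic case, $X\cong\C^2$ by Proposition \ref{prop:alg}. In the foliated case, Proposition \ref{prop:fol} shows that $X$ is $\C^2$ or $\D\times\C$, and Proposition \ref{prop:disc} excludes the latter. This proves (ii). Conversely, Appendix \ref{app} gives a complete K\"ahler metric on $\C^2$ with $S\ge9/5$.
\end{proof}

\appendix
\section{An explicit metric on $\C^2$}\label{app}

We use the Calabi ansatz. Put $s=\log(|z|^2+|w|^2)$, and let $\tau\colon\R\to(0,1)$ solve
\[
 \tau'=\phi(\tau),\qquad\phi(\tau)=\tau(1-\tau)^3 .
\]
Let $\omega=\ddbar P(s)$, where $P'=\tau$. Near the origin, $\tau$ is an analytic function of $e^s$ with a simple zero. So $\omega$ is a smooth K\"ahler metric on $\C^2$. It is complete, because $\int^1\phi^{-1/2}d\tau=\infty$. Its determinant is $\tau\phi\,e^{-2s}$, and therefore
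\[
 S(\omega)=\frac{2-(\tau\phi)_{\tau\tau}}{\tau}=18-36\tau+20\tau^2\ge\frac95 .
\]
The product with a sufficiently large multiple of the Poincar\'e metric on $\D^{n-2}$ is complete and has $S\ge1$. For $n\ge3$, the underlying contractible Stein manifold $\C^2\times\D^{n-2}$ is not biholomorphic to $\C^n$.

\end{document}
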